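# Characters of all irreducible highest weight modules over symmetrizable Kac–Moody algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Kazhdan–Lusztig type formula for the character and the $\mathfrak n$-cohomology of every irreducible highest weight module over every symmetrizable Kac–Moody algebra. There is no hypothesis on the highest weight. The formula adds two rules for imaginary roots to the Kazhdan–Lusztig recursion. As a special case we deduce the Feigin–Frenkel conjecture for all regular blocks at the critical level.

## 1. Introduction

Let $\mathfrak g=\mathfrak n^-\oplus\mathfrak h\oplus\mathfrak n$ be a complex symmetrizable Kac–Moody algebra, and put $\mathfrak b=\mathfrak h\oplus\mathfrak n$. Normalize the invariant form so that $(\alpha_i,\alpha_i)\in2\mathbb Z_{>0}$ for the simple roots $\alpha_i$. Let $Q$ be the root lattice, and write $y\le x$ if $x-y\in Q^+=\sum\mathbb N\alpha_i$. Put $\operatorname{mult}\beta=\dim\mathfrak g_\beta$. For $x\in\mathfrak h^*$, let $M(x)$ and $L(x)$ be the Verma module and the irreducible module **of highest weight $x-\rho$**.

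### Previous results

In finite type, $\operatorname{ch}L(x)$ is given by the Kazhdan–Lusztig conjecture, proved by Beilinson–Bernstein and Brylinski–Kashiwara. Kashiwara, Kashiwara–Tanisaki and Casian extended it to Weyl group orbits of dominant integral weights of Kac–Moody algebras. Kashiwara and Tanisaki then treated regular positive rational weights that avoid the hyperplanes attached to imaginary roots [KT1], and all non-critical weights in affine type [KT2]. Fiebig [Fi] described in Coxeter-theoretic terms the blocks that involve no imaginary roots and contain a dominant or antidominant weight; see also [EW]. In all these cases a block is a single orbit of a Coxeter group.

At the critical level of an untwisted affine algebra, Feigin and Frenkel conjectured a formula for regular blocks. Generic, dominant and subgeneric cases are known; see [A, AF] and the references there. Dhillon and Yang have announced a proof for the regular block [DY].

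In indefinite type, Kac and Kazhdan [KK] determined which multiplicities $[M(x):L(y)]$ are nonzero. I know of no previous general formula for their values when imaginary roots intervene. For recent work on small cases of this problem, for rank two Borcherds algebras, see [PST].

### Results

Define
$$p_{x,y}=\sum_k(-v)^k\dim H^k(\mathfrak n,L(x))_{y-\rho}.$$
By the Euler–Poincaré principle,
$$\operatorname{ch}L(x)=\sum_{y\le x}p_{x,y}(1)\operatorname{ch}M(y).$$
The matrix $p$ is unitriangular, and $p_{x,y}\in v\mathbb Z[v]$ for $y<x$. Let a bar denote $v\mapsto v^{-1}$, and put $R=p^{-1}\bar p$. Then $R\bar R=1$, and $R$ determines $p$ by the usual recursion
$$\overline{p_{x,y}}-p_{x,y}=\sum_{y<z\le x}p_{x,z}R_{z,y}.$$

**Theorem A.** *The matrix $R$ is the unique unitriangular matrix over $\mathbb Z[v^{\pm1}]$ with $R\bar R=1$ that satisfies the following rules for all $y<x$. Here $\beta=x-y$.*

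**(R0)** *$R_{x,y}=0$ unless $(x,x)=(y,y)$. In the remaining rules, assume $(x,x)=(y,y)$.*

**(R1)** *Suppose $(\beta,\alpha_i)>0$. Put $s=s_i$, $a=\langle x,\alpha_i^\vee\rangle$ and $b=\langle y,\alpha_i^\vee\rangle$. Then*
$$R_{x,y}=\begin{cases}R_{sx,sy}&\text{if }a\notin\mathbb Z\text{ or }ab>0,\\ vR_{sx,sy}&\text{if }ab=0,\\ R_{sx,sy}+(v-v^{-1})R_{sx,y}&\text{if }a\in\mathbb Z\text{ and }ab<0.\end{cases}$$

**(R2)** *If $\beta=\beta'+\beta''$, where $\beta'$ and $\beta''$ have disjoint, mutually orthogonal supports, then $R_{x,y}=R_{x,x-\beta'}R_{x,x-\beta''}$.*

**(R3)** *Suppose $\beta$ has connected support, $(\beta,\alpha_i)\le0$ for all $i$, and $(\beta,\beta)<0$. Then*
$$R_{x,y}=(v-v^{-1})N(v)\quad\text{with}\quad N\in\mathbb N[v],\quad N(1)=\sum_{n\ge1}\operatorname{mult}(\beta/n).$$

**(R4)** *Suppose $\beta$ is a multiple of the minimal positive imaginary root $\delta$ of an affine subdiagram, so that $(x,\delta)=0$. Then there are integers $e_{nj}\ge0$ with*
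$$\sum_{n\ge0}R_{x,x-n\delta}\,u^n=\prod_{n\ge1}\ \prod_{j=1}^{\operatorname{mult}(n\delta)}\frac{1-v^{e_{nj}-1}u^n}{1-v^{e_{nj}+1}u^n}.$$

The rules compute $R$ by induction on the height of $\beta$, which proves the uniqueness assertion. Rules (R1) and (R2) lower the height. If neither applies, then $\beta$ has connected support and $(\beta,\beta)\le0$. Equality forces the support to be affine and $\beta=n\delta$.

The identity $R\bar R=1$ expresses $R_{x,y}+\overline{R_{x,y}}$ through shorter intervals. In (R3) this gives $N-\bar N$, which together with $N(1)$ determines the polynomial $N$. In (R4) the same argument determines $\sum_jv^{e_{nj}}$ from the $e_{kj}$ with $k<n$.

On a regular Weyl group orbit, (R1) is the familiar recursion for $R$-polynomials. Rules (R3) and (R4) are the new ones.

**Example.** Take rank two with off-diagonal Cartan entries $-3$. Let $\langle x,\alpha_1^\vee\rangle=1$ and $\langle x,\alpha_2^\vee\rangle=-4$. The weights $x-m\alpha_1-n\alpha_2$ with $0\le m,n\le3$ and the same norm as $x$ have $(m,n)=(0,0),(1,0),(3,2),(3,3)$. Number them $0,1,2,3$, and put $z=v-v^{-1}$. The rules give
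$$R_{01}=R_{23}=z,\quad R_{12}=2z,\quad R_{02}=R_{13}=2vz,\quad R_{03}=2(1+v^2)z.$$
Hence $p_{01}=-v$, $p_{02}=0$ and $p_{03}=-2v$.

Rule (R3) comes from the next theorem. It shows that the lower bound of [KK] for the number of singular vectors is exact in this range.

**Theorem B.** *Let $(x,x)=(y,y)$, and let $\beta=x-y$ be as in (R3). Then, in category $\mathcal O$, $\operatorname{Ext}^k(M(y),M(x))$ has dimension $\sum_n\operatorname{mult}(\beta/n)$ for $k=0,1$, and vanishes for $k\ge2$.*

Finally, let $\mathfrak g$ be untwisted affine, with finite part of rank $\ell$, and let $(x,\delta)=0$. Let $\Phi$ be the set of finite roots $\alpha$ with $n_\alpha:=\langle x,\alpha^\vee\rangle\in\mathbb Z$. Assume $n_\alpha>0$ for $\alpha\in\Phi^+$. The integral Weyl group $W_a=W(\Phi)\ltimes\mathbb Z\Phi^\vee$ acts simply transitively on alcoves. For $A=w^{-1}A^+$, with $A^+$ the fundamental alcove, put $x_A=wx$. Let $\mathsf p_{B,A}$ be Lusztig's periodic polynomials [L1], normalized as in [So, §4].

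**Theorem C.** *For every alcove $A$,*
$$\operatorname{ch}L(x_A)=\frac{\prod_{n\ge1}(1-e^{-n\delta})^\ell}{\prod_{\alpha\in\Phi^+}(1-e^{-n_\alpha\delta})}\sum_B\mathsf p_{B,A}(-1)\operatorname{ch}M(x_B).$$

Section 8 derives from this the usual multiplicity form of the Feigin–Frenkel conjecture. Singular and twisted critical blocks are covered by Theorem A.

### Method

We replace the flag manifold by a space of coloured divisors on a line, as in [SV, BFS]. The entries of $R$ become weight polynomials of cohomology groups of tori. Rule (R3) then follows from Artin vanishing. Rule (R4) also uses the Frenkel–Teleman computation of self-extensions of critical Verma modules. Weights on such configuration spaces are studied for other purposes in [SW, BF].

## 2. Truncation and quantization

Fix $x\in\mathfrak h^*$ and $\beta\in Q^+$, and put $\lambda=x-\rho$. The letters $\gamma,\eta$ denote elements of $Q^+$ that are $\le\beta$.

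Let $\mathcal O_x$ be the category of $\mathfrak h$-semisimple $\mathfrak g$-modules with finite-dimensional weight spaces and weights in $\lambda-Q^+$. The functor $M\mapsto M_{\lambda-\gamma}$ is represented by
$$P_\gamma=U(\mathfrak n^-)\otimes\bigoplus_{\eta\le\gamma}U(\mathfrak n)_\eta,$$
which has a finite Verma flag. Put $\mathsf A=\operatorname{End}(\bigoplus_\gamma P_\gamma)^{\rm op}$.

This is a finite-dimensional quasi-hereditary algebra, with idempotents $1_\gamma$. The exact functor $M\mapsto\bigoplus_\gamma M_{\lambda-\gamma}$ sends $M(x-\gamma)$, its contragredient dual and $L(x-\gamma)$ to the standard, costandard and simple modules $\Delta_\gamma,\nabla_\gamma,L_\gamma$. By the PBW theorem, $\dim\mathsf A=\sum_\gamma(\dim\Delta_\gamma)^2$, and $\mathsf A$ is generated by the $1_\gamma$ and the Chevalley operators between these weight spaces.

Take the Koszul resolution of the $\mathfrak b$-module $\mathbb C_{\lambda-\gamma}$, discard the weights outside $\lambda-Q^+$, and induce to $\mathfrak g$. This resolves $M(x-\gamma)$ by sums of the $P_\eta$ with $\eta\le\gamma$. Thus, for $M\in\mathcal O_x$,
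$$\operatorname{Ext}^k_{\mathsf A}(\Delta_\gamma,M)=\operatorname{Ext}^k(M(x-\gamma),M)=H^k(\mathfrak n,M)_{\lambda-\gamma}.$$
The middle group may be taken in $\mathcal O_x$ or in the category of all weight modules. These identifications respect Yoneda products.

Let $\Gamma\subset\mathbb C$ be the subgroup generated by $1$ and the numbers $(x,\alpha_i)$. Write a point $q$ of the torus $\operatorname{Hom}(\Gamma,\mathbb C^\times)$ as $c\mapsto q^c$. Let $\mathbf f$ be the free algebra on letters $\theta_i$ modulo the radical of Lusztig's form at this parameter [L2, §1.2].

Define $\mathsf A_q$ as above, using the quantum group with both halves $\mathbf f$ and relations
$$[E_i,F_j]=\delta_{ij}(K_i-K_i^{-1}).$$
Modules are $Q^+$-graded, and $K_i$ acts in degree $\gamma$ by $q^{(\lambda-\gamma,\alpha_i)}$. Multiplying each $K_i$ by $e^{-t}$ gives a flat deformation $\tilde{\mathsf A}_q$ over $\mathbb C[[t]]$, with truncated Verma modules $\tilde\Delta_\gamma$.

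**Lemma 2.1.** *For $q$ in a dense Zariski open set, there is an isomorphism $\mathsf A_q\cong\mathsf A$ preserving the $1_\gamma$.*

*Proof.* On a dense open set, the $\mathsf A_q$ form an algebraic family with a fixed monomial basis. Etingof and Kazhdan [EK, Theorem 4.2] give an equivalence between the classical and quantum categories $\mathcal O$ over $\mathbb C[[\hbar]]$ that is the identity on underlying $\mathfrak h$-graded modules. It therefore matches the representing objects $P_\gamma$.

So the required isomorphism exists over $\mathbb C((\hbar))$ at the point $q^c=e^{\hbar c/2}$. Distinct exponentials are linearly independent, so this point lies over the generic point of the torus. Apply Chevalley's constructibility theorem to the scheme of isomorphisms. ∎

Call $q$ *admissible* if it lies in this open set and has finite order. Admissible points are Zariski dense. Fix one and identify $\mathsf A_q$ with $\mathsf A$. This identifies the standard modules, since they are defined by the idempotents.

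**Lemma 2.2.** *For large $m$, every finite-dimensional $\mathsf A$-module is a subquotient of a finite sum of modules $\tilde\Delta_\gamma/t^m$.*

*Proof.* Each Shapovalov matrix of $\tilde\Delta_\gamma$ is a Laurent polynomial in $e^t$. Its leading coefficient is a nonzero multiple of the matrix of the nondegenerate form on $\mathbf f$. So over $\mathbb C((t))$ the $\tilde\Delta_\gamma$ are absolutely simple and pairwise non-isomorphic.

By dimension, $\tilde{\mathsf A}_q$ embeds with finite colength in $V=\bigoplus_\gamma\operatorname{End}_{\mathbb C[[t]]}\tilde\Delta_\gamma$. As a left module, $V$ is a sum of modules $\tilde\Delta_\gamma$. If $t^mV\subset t\tilde{\mathsf A}_q$, then $\mathsf A$ is a subquotient of $V/t^mV$. ∎

Fix such an $m$, and put $\Lambda=\mathbb C[t]/t^m$.

## 3. Modules as perverse sheaves

Write $\beta=\sum n_i\alpha_i$, and let $Y=Y^\beta=\prod_i\operatorname{Sym}^{n_i}\mathbb A^1$ be the space of coloured divisors of degree $\beta$. Let $j_\gamma:Y_\gamma\to Y$ be the locus where the multiplicity at $0$ is exactly $\gamma$. This is an affine embedding. The stratum $Y_\gamma$ is the space $\mathbb G_m^{(\beta-\gamma)}$ of divisors of degree $\beta-\gamma$ on $\mathbb G_m$.

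On the open subset of $Y_\gamma$ where the nonzero points are distinct, take the rank one local system with the following monodromies:

- $-q^{(\alpha_i,\alpha_i)}$ for a half-twist of two points of colour $i$;
- $q^{2(\alpha_i,\alpha_j)}$ for a full twist of points of colours $i\ne j$;
- $q^{2(\gamma-\lambda,\alpha_i)}$ for a loop of a point of colour $i$ around $0$.

Let $\Omega_\gamma$ be its perverse intermediate extension to $Y_\gamma$. Define $\tilde\Omega_\gamma$ over $\Lambda$ by multiplying the last monodromy by $e^{2t}$. It is the tensor product of $\Omega_\gamma$ with a unipotent local system on $Y_\gamma$.

Let $\mathcal P\subset\operatorname{Perv}(Y)$ be the full subcategory of objects $\mathcal N/\mathcal N'$, where $t\mathcal N\subset\mathcal N'\subset\mathcal N$ are subobjects of a finite sum of sheaves $j_{\gamma!}\tilde\Omega_\gamma$.

**Proposition 3.1.** *The category $\mathcal P$ is closed under subquotients. There is an equivalence $\mathsf A\text{-mod}\simeq\mathcal P$ sending $\Delta_\gamma,L_\gamma,\nabla_\gamma$ to $j_{\gamma!}\Omega_\gamma,\ j_{\gamma!*}\Omega_\gamma,\ j_{\gamma*}\Omega_\gamma$.*

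This is a variant of the equivalence in [BFS]. Our description of $\mathcal P$ makes its stability under Frobenius evident.

*Proof.* **Step 1: diagrams.** Let $J$ be a set with $n_i$ elements of colour $i$, and write $\alpha_a=\alpha_i$ if $a$ has colour $i$. For $S\subset J$, put $|S|=\sum_{a\in S}\alpha_a$, and let $G_S$ be the group of colour-preserving permutations of $S$. Put $G=G_J$, and let $\pi:\mathbb C^J\to Y$ be the quotient map. The functor $\Pi=(\pi_*-)^G$ is exact on $G$-equivariant perverse sheaves.

Put $z_0=0$ and consider the arrangement $z_a=z_b$, for $a,b\in J\sqcup\{0\}$. Its real faces $C$ are the ordered partitions of $J\sqcup\{0\}$. Write $C\le C'$ if $C'$ refines $C$. Let $C\circ C'$ be obtained by refining each block of $C$ according to $C'$.

By [KS, Theorem 8.1], perverse sheaves smooth along this arrangement are equivalent to diagrams of the following kind. A diagram consists of finite-dimensional spaces $E_C$ and transitive systems of maps $\mathsf r:E_C\to E_{C'}$ and $\mathsf m:E_{C'}\to E_C$, for $C\le C'$, with $\mathsf{rm}=1$. For arbitrary faces, let $\phi_{CC'}:E_C\to E_{C'}$ be the composite $\mathsf{rm}$ through the smallest face. One requires:

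- $\phi_{CC''}=\phi_{C'C''}\phi_{CC'}$ whenever a segment meets $C,C',C''$ in this order;
- $\phi_{CC'}$ is invertible for adjacent open faces of a flat.

The space $E_C$ is the stalk along $C$ of the $!$-restriction to $\mathbb R^J$, which is concentrated in one degree. The equivalence is compatible with $G$ and with direct images from flats. On the open faces of a flat containing the support, $E_C$ is the generic stalk twisted by the orientation of the real flat, and the maps $\phi$ between adjacent open faces are the half-monodromies.

Every stratum has real points. So a sheaf vanishes on an open union of strata exactly when $E_C=0$ for all faces in that union. For the same reason, and by base change,
$$\Pi\mathcal M=0\iff E_C(\mathcal M)^{\operatorname{Stab}_G(C)}=0\text{ for all }C.\tag{3.1}$$

**Step 2: standard objects.** Put $\mathsf q_{ab}=q^{(\alpha_a,\alpha_b)}$ for $a,b\in J$, and $\mathsf q_{0a}=q^{-(\lambda,\alpha_a)}e^t$. Let $\mathsf q(C,C')$ be the product of the $\mathsf q_{ab}$ over the hyperplanes that strictly separate $C$ from $C'$.

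Let $X_S$ be the flat on which $z_a=0$ for all $a\in S$. Its open faces are words $w$ that use once each letter of $J\setminus S$ and one extra letter $\mathbf 0=S\cup\{0\}$. Define a diagram $W^S$ as follows. The space $E_C$ is the free $\Lambda$-module on the words $w\ge C$, the map $\mathsf m$ is inclusion, and
$$\mathsf r(w)=\mathsf q(w,C'\circ w)\,(C'\circ w)\in E_{C'}.$$
The axioms hold because a segment crosses each hyperplane at most once.

Some segment meets $w,\ C'\circ w,\ C'$ in this order. Hence a map from $W^S$ to a diagram supported on $X_S$ is the same as a map of generic local systems: it extends uniquely by $\mathsf m$, and the extension commutes with $\mathsf r$. So $W^S$ is the extension by zero of its generic local system.

For $B\subset J$, let $\mathsf f_B$ be the span of the orderings of $B$ modulo the kernel of the matrix $\mathsf q(w,w')$. This is the multilinear part of Lusztig's algebra on the letters $B$. Concatenation and twisted deshuffling descend to these quotients [L2, §1.2]. Hence $W^S$ has a quotient $D^S$ with
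$$E_C(D^S)=\mathsf f_{C_1}\otimes\cdots\otimes\mathsf V_T\otimes\cdots\otimes\mathsf f_{C_r},\qquad \mathsf V_T=\bigoplus_{T=B\sqcup S\sqcup B'}\mathsf f_B\otimes\Lambda\mathbf 0\otimes\mathsf f_{B'}.$$
Here $T\cup\{0\}$ is the block of $C$ containing $0$, and the $C_j$ are the other blocks.

Let $j$ be the inclusion of the open torus of $X_S$, whose faces are those with $T=S$. For such a face, $E_C(D^S)$ injects into the product of the $E_w$. So $j^*D^S$ has no nonzero subobject supported on the diagonals, and it is the intermediate extension of its generic local system.

The kernel $\mathcal K$ of $W^S\to D^S$ is generated under $\mathsf m$ by its components with $T=S$. Thus it is the image of $j_!j^*\mathcal K$, and $D^S=j_!j^*D^S$.

Let $G$ act on $D_\gamma=\bigoplus_{|S|=\gamma}D^S$ by relabelling. Then $\Pi D_\gamma=j_{\gamma!}\tilde\Omega_\gamma$. The sign in the half-twist comes from the orientation twist.

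**Step 3: subobjects.** Let $D$ be a finite sum of objects $D_\gamma$, with corresponding spaces $\mathsf V_T$. From now on, subobjects are $G$-stable and $\Lambda$-stable.

Call a face *special* if all its blocks other than $T\cup\{0\}$ are singletons. Then $E_C(D)=\mathsf V_T$. Between special faces with the same $T$, the maps $\phi$ are units of $\Lambda$ that do not depend on $D$. The maps $\mathsf m$ and $\mathsf r$ between special faces give four families of operators: left and right multiplication by a letter $a$, and the twisted derivations $\partial_a^l,\partial_a^r$ that remove $a$.

The subobjects $\mathcal N\subset D$ correspond exactly to the $G$-stable families of $\Lambda$-submodules $\mathsf N_T\subset\mathsf V_T$ preserved by these operators, through
$$E_C(\mathcal N)=\mathsf f_{C_1}\otimes\cdots\otimes\mathsf N_T\otimes\cdots\otimes\mathsf f_{C_r}.$$
Indeed, $\mathsf f_B$ is spanned by words, which forces the inclusion $\supset$. Its dual is spanned by the complete deshufflings, which forces $\subset$. The same two facts show that every such family defines a subdiagram.

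Let $\mathcal Q$ be the abelian category of subquotients of such objects $D$, with equivariant $\Lambda$-linear maps. Choose one $T$ of each degree $|T|\le\beta$, and define an exact functor on $\mathcal Q$ by
$$\mathbf V(\mathcal N/\mathcal N')=\bigoplus_T(\mathsf N_T/\mathsf N'_T)^{G_T}.$$
By (3.1), the functors $\mathbf V$ and $\Pi$ kill the same objects.

**Step 4: the quantum group action.** Identify a word in colours with the sum of all its labellings. Then $\mathbf V(D_\gamma)$ is the part of $\mathbf f\otimes\Lambda\mathbf 0\otimes\mathbf f$ of degree $\le\beta$, where $\mathbf 0$ has degree $\gamma$. The operators of Step 3 induce natural operators on $\mathbf V$: left and right multiplication by $\theta_i$, and derivations $\partial_i^l,\partial_i^r$.

Let $K_i$ act in degree $\eta$ by $q^{(\lambda-\eta,\alpha_i)}e^{-t}$. Left and right derivations commute, and
$$\begin{aligned}\partial_i^l(\theta_jb)&=q^{(\alpha_i,\alpha_j)}\theta_j\partial_i^lb+\delta_{ij}b,&\quad\partial_i^l(b\theta_j)&=(\partial_i^lb)\theta_j+\delta_{ij}K_i^{-1}b,\\ \partial_i^r(b\theta_j)&=q^{(\alpha_i,\alpha_j)}(\partial_i^rb)\theta_j+\delta_{ij}b,&\quad\partial_i^r(\theta_jb)&=\theta_j\partial_i^rb+\delta_{ij}K_i^{-1}b.\end{aligned}\tag{3.2}$$

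Put $\Psi=\bigcap_i\ker\partial_i^l\subset\mathbf V$. The fundamental theorem on Hopf modules, whose proof works degree by degree, gives $\mathbf V=\mathbf f\otimes\Psi$ in degrees $\le\beta$. So $\Psi$ is exact and kills the same objects as $\Pi$.

On $\Psi$ define
$$E_i=\partial_i^r,\qquad F_jb=(K_jb)\theta_j-\theta_jb.$$
By (3.2), these operators preserve $\Psi$ and satisfy $[E_i,F_j]=\delta_{ij}(K_i-K_i^{-1})$ within the range of degrees.

The projection $\Psi(D_\gamma)\to\mathbf V/\sum_i\theta_i\mathbf V=\Lambda\mathbf 0\otimes\mathbf f$ is bijective in these degrees. It turns a monomial in the $F_j$ into right multiplication by the reversed monomial in the $\theta_j$, times a unit depending only on degrees. Hence $\Psi(D_\gamma)=\tilde\Delta_\gamma/t^m$, and $\Psi$ takes $\mathcal Q$ to $\tilde{\mathsf A}_q$-modules.

**Step 5: lifting subobjects.** Let $N\subset\Psi(D)$ be a submodule. By (3.2) and the definition of $F_j$, the space $\mathbf fN$ is stable under both multiplications and both derivations.

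Let $\mathsf N_T$ be spanned by the products $wbw'$, where $b\in\mathbf fN$ is viewed in $\mathsf V_{T'}^{G_{T'}}$ for some $T'\subset T$, and the words $w,w'$ exhaust $T\setminus T'$. By the Leibniz rules, this is a family as in Step 3. Averaging over $G_T$ shows that its invariants are $\mathbf fN$. So $N$ lifts to a subobject of $D$. By exactness, submodules of $\Psi\mathcal M$ lift for every $\mathcal M\in\mathcal Q$.

Likewise, a $\Lambda$-stable subobject $\mathcal K\subset\Pi\mathcal M$ lifts to the image of ${}^pH^0\pi^*\mathcal K\to\mathcal M$.

An exact functor along which all subobjects lift induces a fully faithful functor on the Serre quotient by its kernel; to lift a morphism, lift its graph. Its image is closed under subquotients. So $\Psi$ and $\Pi$ identify their images with the same Serre quotient of $\mathcal Q$. Restricting to objects killed by $t$ and using Lemma 2.2, we obtain $\mathsf A\text{-mod}\simeq\mathcal P$.

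This equivalence sends $\Delta_\gamma$ to $j_{\gamma!}\Omega_\gamma$, and hence $L_\gamma$ to $j_{\gamma!*}\Omega_\gamma$. The image of $\nabla_\gamma$ has socle $j_{\gamma!*}\Omega_\gamma$, and its other composition factors lie on the boundary of $Y_\gamma$. So it embeds in $j_{\gamma*}\Omega_\gamma$. Both have the same class in the Grothendieck group as $j_{\gamma!}\Omega_\gamma$ (see [KT1, Proposition 4.2.3]), so they are equal. ∎

## 4. Weights

Identify the coefficient field $\mathbb C$ with $\overline{\mathbb Q}_l$. Our rank one local systems are tensor products of Kummer sheaves of finite order, pulled back by discriminants, resultants and constant terms. The unipotent factor of $\tilde\Omega_\gamma$ is pulled back from a Jordan block on $\mathbb G_m$.

By [BBD, §6.1], we may transfer these finitely many sheaves, and the Serre subcategory generated by the $L_\gamma$, to the algebraic closure of a finite field of large characteristic. They are defined over a finite field. Normalize $\Omega_\gamma$ to be pure of weight $0$.

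Frobenius pullback fixes each $j_{\gamma!}\tilde\Omega_\gamma$ and multiplies $t$ by a constant independent of $\gamma$. So it preserves $\mathcal P$. Therefore Frobenius acts on the Yoneda groups $\operatorname{Ext}_{\mathcal P}^k$ between mixed sheaves that lie geometrically in $\mathcal P$, compatibly with products. For a mixed Frobenius module $H$, put $\dim_vH=\sum_w(\dim H_w)v^{-w}$, where $H_w$ is the part of weight $w$.

For $y\le x$, write $\Omega^{x,y}$ for the sheaf $\Omega_0$ on $\mathbb G_m^{(x-y)}$ attached to $x$ and $\beta=x-y$. Put
$$\kappa(\gamma)=(\gamma,\gamma)-2(x,\gamma)=(x-\gamma,x-\gamma)-(x,x).$$

**Proposition 4.1.** *Let $\eta\le\gamma\le\beta$.*

(a) *$\dim_v\operatorname{Ext}^k(\Delta_\gamma,\Delta_\eta)=\dim_vH_c^k(\mathbb G_m^{(\gamma-\eta)},\Omega^{x-\eta,x-\gamma})$.*

(b) *$R_{x-\eta,x-\gamma}=\sum_k(-1)^k\dim_v\operatorname{Ext}^k(\Delta_\gamma,\Delta_\eta)$.*

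(c) *$R_{x,y}=R_{-y,-x}$ for all $x,y$.*

(d) *If $\eta<\gamma$ and $\kappa(\eta)=\kappa(\gamma)$, then*
$$\sum_kh^k\dim_v\operatorname{Ext}^k(\Delta_\gamma,\Delta_\eta)=(v+hv^{-1})\sum_{k\ge0}h^kN_k,$$
*where $N_k\in\mathbb N[v^{\pm1}]$ and $N_0\in\mathbb N[v]$.*

*Proof.* Choose a rational point $z\in Y_\gamma$ whose nonzero points are distinct. For $\mathcal M\in\mathcal P$ we claim that
$$\operatorname{Ext}^k_{\mathcal P}(\Delta_\gamma,\mathcal M)=H^k\operatorname{Hom}^\bullet\big(\Omega_{\gamma,z},(j_\gamma^!\mathcal M)_z\big).\tag{4.1}$$
The right side is a cohomological functor that vanishes for $k<0$. There is a natural comparison map in degree $0$, and it is bijective for each $\mathcal M=\nabla_\eta$. Both sides vanish on the $\nabla_\eta$ for $k>0$. Injective objects have filtrations by the $\nabla_\eta$, so the two sides are the same universal $\delta$-functor. By universality, (4.1) respects Frobenius. Dually, $\operatorname{Ext}^k_{\mathcal P}(\mathcal M,\nabla_\gamma)$ is computed by the stalk $\mathcal M_z$.

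Addition of divisors $Y^{\gamma-\eta}\times Y^{\beta-\gamma}\to Y^{\beta-\eta}=\overline{Y_\eta}$ is étale at $(0,z)$. Near that point it pulls $\Omega_\eta$ back to $\Omega^{x-\eta,x-\gamma}\boxtimes\Omega_\gamma$, up to a lisse rank one sheaf of weight $0$. So when $\mathcal M$ is $\Delta_\eta$ or $L_\eta$, these Ext groups are computed by the costalk and the stalk at the origin of $Y^{\gamma-\eta}$.

Dilation contracts $Y^{\gamma-\eta}$ to the origin, and our sheaves are equivariant for a power of this action. By the contraction principle, the costalk at the origin is $R\Gamma_c$ and the stalk is $R\Gamma$. This proves (a).

For a pure complex of weight $0$, the costalk has weights $\ge0$ and $R\Gamma_c$ has weights $\le0$ [BBD, §5.1]. Hence $\operatorname{Ext}^k(\Delta_\gamma,L_\eta)$ is pure of weight $k$. Dually, so is $\operatorname{Ext}^k(L_\eta,\nabla_\gamma)$. By contragredient duality in $\mathcal O_x$, these two groups have the same dimension.

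For a mixed $\mathcal M$, form $[\mathcal M]=\sum_wv^{-w}[\operatorname{gr}^W_w\mathcal M]$ in the free $\mathbb Z[v^{\pm1}]$-module on the $[L_\gamma]$. Standard and costandard objects are orthogonal. So the coefficient of $[\nabla_\gamma]$ in $[\mathcal M]$ is $\sum_k(-1)^k\dim_v\operatorname{Ext}^k(\Delta_\gamma,\mathcal M)$. Likewise, the coefficient of $[\Delta_\gamma]$ is the bar conjugate of $\sum_k(-1)^k\dim_v\operatorname{Ext}^k(\mathcal M,\nabla_\gamma)$. In matrix notation, purity gives
$$[L]=\bar p\,[\nabla]=p\,[\Delta].$$
Hence $[\Delta]=R[\nabla]$, which is (b).

For (c), let $\beta=x-y$ and choose $q$ admissible for both $(x,\beta)$ and $(-y,\beta)$. Inversion on $\mathbb G_m$ preserves the twists. It replaces the exponent $-(\lambda,\alpha_i)$ at $0$ by
$$(\lambda-\beta+\alpha_i,\alpha_i)=-(-y-\rho,\alpha_i).$$
So it exchanges $\Omega^{x,y}$ and $\Omega^{-y,-x}$. Now apply (a) and (b).

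For (d), by (a) we may assume $\eta=0$, $\gamma=\beta$ and $\kappa(\beta)=0$. Write $\Omega^{x,y}=\Pi\,\Omega^J$, where $\Omega^J$ is the corresponding intermediate extension on $\mathbb G_m^J$. Its monodromy along the diagonal $\mathbb G_m$ is $q^{\kappa(\beta)}=1$. So, up to shift and twist, it descends to an equivariant perverse sheaf $\Omega'$, pure of weight $0$, on the torus
$$\mathbb T=\mathbb G_m^J/\mathbb G_m.$$
The invariant function $\prod_az_a$ gives a $G$-equivariant Leray–Hirsch decomposition. This yields the formula in (d), with
$$N_k=\dim_vH_c^k(\mathbb T,\Omega')^G.\tag{4.2}$$
These groups vanish for $k<0$ by Artin vanishing, and $H_c^0$ has weights $\le0$. ∎

## 5. Proof of (R0), (R1) and (R2)

The Casimir operator shows that $p_{x,y}=0$ unless $(x,x)=(y,y)$. This gives (R0).

The complex computing $p_{x,y}$ involves only the Levi subalgebra on the support of $x-y$, and only the numbers $(x,\alpha_i)$ for $i$ in that support. In the situation of (R2), the Künneth formula makes $p$, on the interval $[y,x]$, a tensor product of two matrices. The same then holds for $R$. This gives (R2).

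For (R1), let $\mathfrak l=\mathfrak h+\mathbb Ce_i+\mathbb Cf_i$, and let $\mathfrak u^\pm$ be the nilradicals of the associated parabolic subalgebras. Grade all modules by weights modulo $\mathbb Z\alpha_i$. Each graded piece of $L(x)$, and of its Chevalley complexes for $\mathfrak u^\pm$, lies in the BGG category $\mathcal O$ of $\mathfrak l$.

**The case $a\notin\mathbb Z$.** These pieces are direct sums of simple Verma modules $M_{\mathfrak l}(z)$. By Hochschild–Serre, $\dim H^k(\mathfrak n,L(x))_{z-\rho}$ is the multiplicity of $M_{\mathfrak l}(z)$ in $H^k(\mathfrak u^+,L(x))$.

Let $\Theta$ be Arkhipov's functor: $\Theta M$ is $M[f_i^{-1}]/M$, twisted by a lift of $s$. It is exact on sums of these Verma modules and sends $M_{\mathfrak l}(z)$ to $M_{\mathfrak l}(sz)$. Localization commutes with tensoring by finite-dimensional $\mathfrak l$-modules. So $\Theta$ commutes with the Chevalley complexes, and hence with $H^*(\mathfrak u^+,-)$ and $H_*(\mathfrak u^-,-)$.

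It follows that the $\mathfrak n$-invariants and the $\mathfrak n^-$-coinvariants of $\Theta L(x)$ are both one-dimensional, spanned by the highest vector of its top piece $M_{\mathfrak l}(sx)$. This vector generates $\Theta L(x)$ and lies in every nonzero submodule. So $\Theta L(x)=L(sx)$. Therefore $p_{x,y}=p_{sx,sy}$, and
$$R_{x,y}=R_{sx,sy}\qquad\text{for all }y\in x+Q.\tag{5.1}$$

**The case $a\in\mathbb Z$.** Consider formal sums, bounded above, of symbols $\mathbf M_z$ with $z\in x+Q$ and coefficients in $\mathbb Z[v^{\pm1}]$. Put $\mathbf L_z=\sum_yp_{z,y}\mathbf M_y$. Let bar be the semilinear involution fixing every $\mathbf L_z$. Then
$$\mathbf M_z=\sum_yR_{z,y}\overline{\mathbf M}_y.$$

Call $z$ *positive* if $\langle z,\alpha_i^\vee\rangle>0$. For positive $z$, the module $L(z)$ is $\mathfrak l$-integrable, and hence so is $H^*(\mathfrak u^+,L(z))$. The Hochschild–Serre sequence has two columns. With the cohomology of finite-dimensional $\mathfrak{sl}_2$-modules, it shows that $\mathbf L_z$ is a unitriangular combination of the elements $\mathbf M_y-v\mathbf M_{sy}$ with $y$ positive.

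The span of these elements is therefore stable under bar. So for positive $x$, the element $\mathbf M_x-v\mathbf M_{sx}$ is a combination of the $\overline{\mathbf M}_y-v^{-1}\overline{\mathbf M}_{sy}$ with $y$ positive.

If $sy=y$, comparing coefficients gives $R_{x,y}=vR_{sx,y}$. This is the case $a>0=b$ of (R1). The case $a=0>b$ follows by Proposition 4.1(c).

For positive $x$ and $y$, comparing coefficients gives
$$R_{x,sy}-R_{sx,y}=vR_{sx,sy}-v^{-1}R_{x,y}.$$
Apply this to the positive pair $(-sy,-sx)$ and use Proposition 4.1(c). We get
$$R_{x,sy}-R_{sx,y}=vR_{x,y}-v^{-1}R_{sx,sy}.$$
Hence, for all positive $x,y$ in the coset,
$$R_{sx,sy}=R_{x,y},\qquad R_{x,sy}=R_{sx,y}+(v-v^{-1})R_{x,y}.\tag{5.2}$$
These identities contain the remaining cases of (R1). ∎

## 6. Proof of (R3) and Theorem B

Let $\beta=x-y=\sum n_i\alpha_i$ be as in (R3), so that $\kappa(\beta)=0$. We use the following inequality of Kac [K]:
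$$(\gamma,\beta-\gamma)<0\qquad\text{for }0<\gamma<\beta.\tag{6.1}$$
To prove it, write $\gamma=\sum c_in_i\alpha_i$ with $0\le c_i\le1$. Then
$$(\gamma,\beta-\gamma)=\sum_ic_i(1-c_i)n_i(\alpha_i,\beta)+\sum_{i<j}n_in_j(\alpha_i,\alpha_j)(c_i-c_j)^2.$$
Every term is $\le0$. If the second sum vanishes, connectedness forces all $c_i$ to equal some $c\in(0,1)$. The first sum is then $c(1-c)(\beta,\beta)<0$.

**Vanishing.** We show that $H_c^k(\mathbb T,\Omega')=0$ for $k>0$, for a suitable admissible $q$.

Represent a nonzero cocharacter $\mu$ of $\mathbb T$ by integers $(\mu_a)_{a\in J}$ with minimum $0$. For $n\ge1$ put $\gamma_n=\sum_{\mu_a\ge n}\alpha_a$. Along a generic translate of $\mu$, the function $z_a-z_b$ vanishes to order $\min(\mu_a,\mu_b)$. So the local monodromy in the direction $\mu$ is $q^{\kappa(\mu)}$, where
$$\kappa(\mu):=\sum_{n\ge1}\kappa(\gamma_n)=-\sum_a\mu_a(x+y,\alpha_a)-\sum_{n\ge1}(\gamma_n,\beta-\gamma_n).$$

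Choose a $\mathbb Q$-linear retraction $r:\mathbb C\to\mathbb Q$. Since $(x+y,\beta)=0$, a positive multiple of the function $\mu\mapsto-\sum_a\mu_a\,r((x+y,\alpha_a))$ is a character $f:\mathbb T\to\mathbb G_m$, possibly trivial. By (6.1),
$$\langle f,\mu\rangle\ge0\ \Longrightarrow\ r(\kappa(\mu))>0\ \Longrightarrow\ \kappa(\mu)\ne0.$$

Choose a smooth complete fan refining the subdivision by the hyperplanes $\mu_a=\mu_b$ and $\langle f,\mu\rangle=0$. The cones on which $f\ge0$ define a toric variety $j:\mathbb T\hookrightarrow V$, and $f$ extends to a proper map $V\to\mathbb A^1$. Now choose an admissible $q$ with $q^{\kappa(\mu)}\ne1$ for the finitely many primitive ray vectors $\mu$ of $V$.

We claim that $j_!\Omega'=j_*\Omega'$. A boundary orbit $O$ has a toric chart $\mathbb A^d\times O$ with $d>0$. For each pair $a,b$, one of the characters $\chi=(z_a/z_b)^{\pm1}$ is regular on this chart. Either $\chi$ is pulled back from $O$, or it vanishes on $0\times O$, in which case $1-\chi$ is a unit near the orbit. So near the orbit, up to a lisse twist, $\Omega'$ is the external product of a sheaf on $O$ and $d$ Kummer sheaves. These Kummer sheaves are nontrivial by the choice of $q$. The claim follows from the Künneth formula.

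Put $\mathcal K=f_!\Omega'$ on $\mathbb G_m$. By the claim and properness, $\mathcal K=f_*\Omega'$, and the $!$-extension and $*$-extension of $\mathcal K$ across $0$ agree. Since $f$ is affine, $\mathcal K$ lies in perverse degrees $\le0$. With $\iota:\mathbb G_m\to\mathbb P^1\setminus\{0\}$ the inclusion, we obtain
$$R\Gamma_c(\mathbb T,\Omega')=R\Gamma(\mathbb P^1\setminus\{0\},\iota_!\mathcal K).$$
This lies in degrees $\le0$ by Artin vanishing. (A similar one-sided extension is used in the Deligne–Katz fibre functor for convolution on $\mathbb G_m$.)

By (4.2) and Proposition 4.1, $\operatorname{Ext}^k(M(y),M(x))$ vanishes for $k\ge2$ and has dimension $N_0(1)$ for $k=0,1$. Moreover $R_{x,y}=(v-v^{-1})N_0$ with $N_0\in\mathbb N[v]$.

**The value $N_0(1)$.** Let $\tilde M=M(x+t\rho)$ be the classical deformed Verma module over $\mathbb C[[t]]$. Let $C$ be the cokernel of the injective Shapovalov map from $\tilde M$ to its dual. The determinant formula of [KK] gives
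$$\operatorname{ch}C=\sum_{\substack{\alpha>0,\ n\ge1\\2(x,\alpha)=n(\alpha,\alpha)}}\operatorname{mult}(\alpha)\operatorname{ch}M(x-n\alpha).$$

Let $\tilde H^k$ be the component of $H^k(\mathfrak n,\tilde M)$ at depth $\beta$ below the highest weight. The dual Verma module has no cohomology at this depth, so $\tilde H^{k+1}$ is the corresponding component of $H^k(\mathfrak n,C)$.

We have $\tilde H^0=0$. By the vanishing just proved and Nakayama's lemma, $\tilde H^k=0$ for $k\ge2$. Taking Euler characteristics gives
$$\dim_{\mathbb C}\tilde H^1=\sum_n\operatorname{mult}(\beta/n).$$

The space $\tilde H^1$ consists of singular vectors of $C$. The Casimir operator acts on it by two scalars whose difference is $2t(\rho,\beta)$. So $t$ kills $\tilde H^1$, and
$$\operatorname{Hom}(M(y),M(x))=\ker(t:\tilde H^1\to\tilde H^1)=\tilde H^1.$$
This proves (R3) and Theorem B. ∎

## 7. Proof of (R4)

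Passing to a Levi subalgebra, assume that $\mathfrak g$ is affine and $(x,\delta)=0$. Put
$$\mathcal E_n^k=\operatorname{Ext}^k(M(x-n\delta),M(x)).$$
Tensoring with the one-dimensional module of weight $-\delta$ makes $\mathcal E=\bigoplus_{n,k}\mathcal E_n^k$ an algebra under the Yoneda product.

**Proposition 7.1.** *The algebra $\mathcal E$ is free graded-commutative. For each $n\ge1$ it has $\operatorname{mult}(n\delta)$ generators in $\mathcal E_n^0$ and the same number in $\mathcal E_n^1$.*

In the untwisted case this is due to Frenkel and Teleman [FT]. We give their argument in a form that includes the twisted case.

*Proof.* Realize $\mathfrak g$ by loops in a simple Lie algebra $\dot{\mathfrak g}$, twisted by a diagram automorphism $\sigma$. The PBW graded module of $M(x)$ is $S(\mathfrak g/\mathfrak b)$, the ring of polynomial functions on the completion of $\mathfrak n$.

Choose homogeneous basic invariants $I_j$ of $\dot{\mathfrak g}$ that are $\sigma$-eigenvectors. Let $I_{j,n}$ be the coefficient of $z^n$ in $I_j(\xi(z))$, for $\xi\in\mathfrak n$. For each $n\ge1$, exactly $\operatorname{mult}(n\delta)$ indices $j$ occur.

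Slofstra [Sl, Theorem 2.6] proves that $\bigoplus_nH^*(\mathfrak n,S(\mathfrak g/\mathfrak b))_{-n\delta}$ is free graded-commutative on the $I_{j,n}$ and the $1$-cocycles
$$e\in\mathfrak g_\alpha\ \longmapsto\ (\nu,\alpha)\,\partial_eI_{j,n}.\tag{7.1}$$
Here $\nu$ is a certain fixed element of $\mathfrak h^*$, and $\partial_e$ is the directional derivative.

By Feigin–Frenkel [FF], the critical level vertex algebra of $\dot{\mathfrak g}$ has homogeneous central elements $S_j$ with symbols $I_j$. We may take them to be $\sigma$-eigenvectors. Objects of $\mathcal O_x$ are $\sigma$-twisted modules over this vertex algebra [Li].

The modes $S_{j,n}$ of weight $-n\delta$ therefore give natural homomorphisms $M\otimes\mathbb C_{-n\delta}\to M$, compatible with the shifts. By naturality they define central elements of $\mathcal E$. Their symbols in $M(x)$ are the $I_{j,n}$, because reordering and the action of $\mathfrak b$ on the highest vector lower the PBW degree.

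Deform $x$ to $x+t\nu$. The Koszul resolutions and their Hom complexes deform flatly, so the Bockstein map $\partial$ is a derivation of $\mathcal E$ of cohomological degree one. Applying $\partial$ to $[S_{j,n},b]=0$, for $b\in\mathcal E$, shows that $\partial S_{j,n}$ is graded-central.

The coefficient of $t$ in the action of $e\in\mathfrak g_\alpha$ on the deformed Verma module has leading PBW term $(\nu,\alpha)\partial_e$. So the symbol of $\partial S_{j,n}$ is (7.1).

Finally, the Koszul resolution of $M(x)$ is filtered free. Its associated graded is the Koszul resolution of $S(\mathfrak g/\mathfrak b)$ over $S(\mathfrak g/\mathfrak h)$. So cocycles lift to filtered chain maps, and a Yoneda product has a representative whose symbol is the product of the symbols.

The monomials in the $S_{j,n}$ and $\partial S_{j,n}$ thus lift a basis of the cohomology of the PBW graded Chevalley complex. That complex is finite-dimensional in each weight, so these monomials form a basis of $\mathcal E$. ∎

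Apply Section 4 with $\beta=n\delta$. For $a+k\le n$, the identification $\mathcal E_k=\operatorname{Ext}^*(\Delta_{(a+k)\delta},\Delta_{a\delta})$ gives a grading of $\mathcal E_k$. Let $\mathsf d_a$ be the operator that acts by $-w$ on the part of weight $w$. Then
$$\mathsf d_a(bc)=(\mathsf d_ab)\,c+b\,(\mathsf d_{a+k}c)\qquad(b\in\mathcal E_k).\tag{7.2}$$
By Proposition 4.1(a), the trace of $\mathsf d_a$ on each $\mathcal E_k^r$ is independent of $a$, because $(\delta,\alpha_i)=0$ for all $i$.

By (7.2), these operators preserve the powers of the augmentation ideal. Pass to the associated graded algebra. It is free graded-commutative on the spaces $V_k^\epsilon$ of indecomposables, where $\epsilon=0,1$.

We claim that $\mathsf d_a|V_k^\epsilon$ is independent of $a$, and argue by induction on $k$. By induction and (7.2), the action on decomposables of degree $k$ is independent of $a$. Hence so is the trace on $V_k^\epsilon$.

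Suppose $a+k<n$. Take $b\in V_k^\epsilon$ and $0\ne c\in V_1^{1-\epsilon}$. Applying (7.2) to $bc=cb$ gives
$$(\mathsf d_a-\mathsf d_{a+1})b\otimes c=b\otimes(\mathsf d_a-\mathsf d_{a+k})c\quad\text{in }V_k^\epsilon\otimes V_1^{1-\epsilon}.$$
So $\mathsf d_a-\mathsf d_{a+1}$ is a scalar on $V_k^\epsilon$. Its trace is zero, which proves the claim.

Thus $\mathsf d_0$ is a derivation in degrees $\le n$. Let $d_{kj}$ and $d'_{kj}$ be its eigenvalues on $V_k^0$ and $V_k^1$. Then
$$\sum_{k\le n,\ r}u^kh^r\dim_v\mathcal E_k^r\equiv\prod_{k\le n}\prod_j\frac{1+hv^{d'_{kj}}u^k}{1-v^{d_{kj}}u^k}\pmod{u^{n+1}}.$$

By Proposition 4.1(d), every $d_{kj}\ge1$, and the left side equals $1$ at $h=-v^2$. By induction on $k$, it follows that $d'_{kj}=d_{kj}-2$ after reordering.

Put $e_{kj}=d_{kj}-1$ and $h=-1$. By Proposition 4.1(b), we obtain (R4) modulo $u^{n+1}$. The series determines the multisets $\{e_{kj}\}_j$, so they do not depend on $n$. This proves (R4) and completes the proof of Theorem A. ∎

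## 8. The Feigin–Frenkel conjecture

We use the notation of Theorem C.

**The Hecke action.** Let $\mathcal M$ be the module of formal sums, bounded above, of the $\mathbf M_y$ with $y\in W_ax+\mathbb Z\delta$. By the linkage principle of [KK], it contains the corresponding $\mathbf L_y$ and is stable under bar. Put $u\mathbf M_y=\mathbf M_{y-\delta}$. This operator commutes with bar.

For a simple reflection $s$ of $W_a$, define
$$H_s\mathbf M_y=\begin{cases}\mathbf M_{sy}&\text{if }sy<y,\\ \mathbf M_{sy}+(v^{-1}-v)\mathbf M_y&\text{if }sy>y.\end{cases}$$
A simple root of $W_a$ can be moved to a simple root of $\mathfrak g$ by successive non-integral simple reflections [KT1, proof of Lemma 2.2.4]. By (5.1), the identities (5.2) therefore hold for $s$. They say that $H_s-v^{-1}$ commutes with bar.

Lusztig's periodic module has the alcoves as a basis. Its operator $\underline H_s$ sends $A$ to $As+v^{-1}A$ if $As$ lies below $A$, and to $As+vA$ otherwise. The map $\varpi$ defined by $A\mapsto\mathbf M_{x_A}$ and $v\mapsto-v$ intertwines $\underline H_s$ with $H_s-v^{-1}$. In particular, the $H_s$ satisfy the braid relations.

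We recall the definition of the periodic polynomials [So, §4]. For a special point $\omega$, put
$$E_\omega=\sum_{w\in W(\Phi)}v^{l(w)}(\omega+wA^+).$$
The Hecke submodule generated by the $E_\omega$ has a semilinear involution that fixes them and commutes with the $\underline H_s$. The element $\sum_B\mathsf p_{B,A}B$ is the self-dual element of this submodule that lies in $A+\sum_{B\text{ below }A}v\mathbb Z[v]B$.

**The images of the $E_\omega$.** Fix $\omega$ and put $y=x_{\omega+A^+}$. For the standard parabolic subgroup $W_f\cong W(\Phi)$ of $W_a$ determined by $\omega$, we have
$$\mathbf e:=\varpi(E_\omega)=\sum_{w\in W_f}(-v)^{l(w)}H_w\mathbf M_y.$$
The elements $\mathbf M_{wy}=H_w\mathbf M_y$, for $w\in W_f$, form a basis of $\mathcal M$ over $\mathbb Z[v^{\pm1}]((u))$.

Each of $\mathbf e$ and $\bar{\mathbf e}$ spans the common $(-v)$-eigenspace of the $H_s$ with $s\in W_f$. So $\mathbf e=F\bar{\mathbf e}$ for a scalar $F$ with $F\bar F=1$.

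Let $\xi$ be the coefficient of $\overline{\mathbf M}_y$ in the basis $\{\overline{\mathbf M}_{wy}\}$. Then
$$F=\xi(\mathbf e),\qquad \xi(\mathbf M_y)=\sum_nR_{y,y-n\delta}u^n.$$

Let $X^\mu$ be Bernstein's commuting elements of the Hecke algebra. Thus $X^\mu=H_{t_\mu}$ when the translation $\mu$ is dominant for $W_f$. For such $\mu$, each step of a reduced expression of $t_\mu$ lowers $y$, and each step for $t_{-\mu}$ raises it. Moreover, if $sz>z$, then the coefficient of $\overline{\mathbf M}_z$ in $H_sb$ equals the coefficient of $\overline{\mathbf M}_{sz}$ in $b$. Since $t_\mu y=y-\langle y,\mu\rangle\delta$, we get
$$X^\mu\mathbf M_y=u^{\langle y,\mu\rangle}\mathbf M_y,\qquad \xi\circ X^\mu=u^{\langle y,\mu\rangle}\xi.$$

After inverting the elements $1-X^{\alpha^\vee}$, the Hecke algebra has a basis of intertwiners $\tau_w$ over the commutative subalgebra. They satisfy $\tau_1=1$ and $X^\mu\tau_w=\tau_wX^{w^{-1}\mu}$. Since $y$ is regular, $\xi(\tau_w\mathbf M_y)=0$ for $w\ne1$.

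By Macdonald's formula for the symmetrizer [M, §5.5], the coefficient of $\tau_1$ in $\sum_w(-v)^{l(w)}H_w$ is
$$\prod_{\alpha>0}\frac{1-v^2X^{\alpha^\vee}}{1-X^{\alpha^\vee}}.$$
The values of $y$ on the positive coroots of $W_f$ are the numbers $n_\alpha$. Hence
$$F=\Big(\sum_nR_{y,y-n\delta}u^n\Big)\prod_{\alpha\in\Phi^+}\frac{1-v^2u^{n_\alpha}}{1-u^{n_\alpha}}.$$

**Applying (R4).** Put
$$\psi_{e,n}=\frac{1-v^{e-1}u^n}{1-v^{e+1}u^n},\qquad m_n=\#\{\alpha\in\Phi^+:n_\alpha=n\}.$$
By (R4), $F=\prod_{n\ge1}\prod_{e\ge0}\psi_{e,n}^{c_{e,n}}$ for integers $c_{e,n}$ with $\sum_ec_{e,n}=\ell-m_n$.

We have $\bar\psi_{e,n}=\psi_{-e,n}^{-1}$. By induction on $n$, the identity $F\bar F=1$ therefore forces $c_{e,n}=0$ for $e>0$. So
$$F=\bar g/g,\qquad g=\prod_{n\ge1}(1-vu^n)^{\ell-m_n}.$$

Thus $g\,\varpi(E_\omega)$ is bar-invariant, and $g$ does not depend on $\omega$. It follows that $g\varpi$ intertwines the two involutions. By the uniqueness of a bar-invariant element in $\mathbf M_{x_A}+\sum_{z<x_A}v\mathbb Z[v]\mathbf M_z$,
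$$\mathbf L_{x_A}=g\sum_B\mathsf p_{B,A}(-v)\,\mathbf M_{x_B}.$$
Setting $v=1$ proves Theorem C. ∎

**Multiplicity form.** The restricted Verma module $M^{\rm res}(y)$ has character $\prod_n(1-e^{-n\delta})^\ell\operatorname{ch}M(y)$; see [AF]. Translating an alcove by $-\alpha^\vee$ subtracts $n_\alpha\delta$ from $x_A$.

Kato's formula [So, §6] says that the generic polynomials $\mathsf g_{B,A}$ arise from the $\mathsf p_{B,A}$ by applying $\prod_{\alpha>0}(1-v^2t_{-\alpha^\vee})^{-1}$. So Theorem C reads
$$\operatorname{ch}L(x_A)=\sum_B\mathsf g_{B,A}(-1)\operatorname{ch}M^{\rm res}(x_B).$$

Lusztig's inversion formula [L1; So, §6] gives $\sum_B\mathsf g_{B,A}(-1)\,\mathsf p_{w_0B,w_0C}(1)=\delta_{A,C}$, where $w_0$ is the longest element of $W(\Phi)$. Therefore
$$[M^{\rm res}(x_B):L(z)]=\sum_{A:\ x_A=z}\mathsf p_{w_0B,w_0A}(1).$$
When no two contributing alcoves give the same weight, this is the multiplicity formula conjectured by Feigin and Frenkel (see [AF]), in the alcove conventions of [So].
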